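\documentclass[reqno]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{\rm\bfseries Remark}[section]
\newcommand{\Z}{\mathbf Z}

\title{Knot surgery and tori in $S^4$ with the same exterior}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We use the fact that knot surgery is undone by surgering one loop to construct, for each $n=1,2,\dots,\infty$, a $4$-manifold which is the exterior of exactly $n$ tori in $S^4$. This answers a question of Larson. A twisted version gives infinitely many Klein bottles with the same exterior.
\end{abstract}

\maketitle

\section{Introduction}

Let $F\subset S^4$ be a closed connected smooth surface, and let $E$ be its exterior, i.e. the complement of an open tubular neighborhood. Call two surfaces \emph{equivalent} (\emph{topologically equivalent}) if a diffeomorphism (homeomorphism) of $S^4$, of either orientation, takes one to the other. The knot complement problem asks how many inequivalent surfaces have the exterior $E$. A knot in $S^3$ is determined by its exterior \cite{GL}. In \cite{Gl} Gluck proved that at most two spheres in $S^4$ share an exterior, and in \cite{Go} Gordon found two that do (see also \cite{CS}). In \cite{Pr} Price proved the same bound for projective planes.

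These bounds come from counting the ways to reglue the tubular neighborhood, and for a torus there are infinitely many ways. Montesinos \cite{M} showed that every regluing of the unknotted torus which gives a homology sphere gives $S^4$. In \cite{L} Larson found knotted tori with infinitely many regluings giving $S^4$, and asked whether distinct tori, possibly infinitely many, can have the same exterior. Here we show that they can, and that every number of them occurs. To our knowledge no exterior was previously known to belong to more than two connected surfaces. We also determine for which types of surfaces the number can be infinite. Our main tool is Akbulut's theorem \cite{A} that a knot surgery disappears when the meridian of the knot is surgered. It lets us put knot groups into $E$ which vanish again once $E$ is filled.

We first fix some notation. If $\partial E=T^3$ and $v\in\pi_1(T^3)$ is primitive, the \emph{filling} $E(v)$ is $E\cup (T^2\times D^2)$ with $\partial D^2$ glued to $v$. Let $T_v=T^2\times 0$ be its core. Every diffeomorphism of $T^3$ is isotopic to a linear one, and a linear one preserving $\pm[\partial D^2]$ extends over the pair $(T^2\times D^2,T^2\times 0)$. So the pair $(E(v),T_v)$ depends only on $v^{\pm1}$.

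Recall that surgering a loop in an oriented $4$-manifold means replacing its neighborhood by $D^2\times S^2$, using one of two framings. This kills the class of the loop in $\pi_1$. We will use the following standard facts.
\begin{enumerate}
\item[(S1)] Homotopic loops are isotopic. So disjoint loops can be surgered in any order, and each may be changed by a homotopy in the manifold obtained so far, its framing being carried along.
\item[(S2)] A given spin structure extends over $D^2\times S^2$ for exactly one of the two framings, the \emph{spin framing}. Changing the spin structure by a class in $H^1(\,\cdot\,;\Z_2)$ which vanishes on the loop does not change this framing.
\item[(S3)] Surgering $S^1\times pt$ in $X\#(S^1\times S^3)$, with either framing, gives $X$.
\end{enumerate}

Next let $T^2\times D^2$ lie in the interior of a $4$-manifold $X$, and let $M$ be the exterior of a knot $K\subset S^3$. The Fintushel--Stern knot surgery \cite{FS} is
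$$X_K=(X-\operatorname{int}(T^2\times D^2))\cup (M\times S^1),$$
where the longitude of $K$ goes to $\partial D^2$, and the meridian of $K$ and the circle $S^1$ go to the two factors of $T^2$. Let $x$ be a copy of the first factor just outside $T^2\times D^2$, with the product framing. The following is the local form of \cite[Theorem 2.2]{A}, a result also found by Auckly \cite{Au}. We include a proof because we need to control the framing and the boundary.

\begin{thm}[Akbulut]\label{A}
The manifolds obtained from $X_K$ and from $X$ by surgering $x$ are diffeomorphic, by a diffeomorphism which is the identity outside a slightly larger tubular neighborhood of the torus.
\end{thm}

\begin{proof}
Push $x$ into $M\times pt$, where it is a $0$-framed meridian of $K$. The unknot gives $M\times S^1=T^2\times D^2$, so it suffices to show that $M\times S^1$ surgered along $x$ is independent of $K$, relative to its boundary.

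Let $W$ be $M\times I$ with a $2$-handle attached along $x$. It is a cobordism from $M$ to a $3$-manifold $M'$. Let $x'\subset M'$ be the framed belt circle. The double of $W$ along $M\sqcup M'$ is $M\times S^1$ surgered along $x$, the doubled handle being $D^2\times S^2$. Turning $W$ over, we see that the same double is $M'\times S^1$ surgered along $x'$.

Now $0$-surgery on $x$ turns $S^3$ into $S^1\times S^2$, in which $K$ meets a fiber sphere once. By the light bulb trick $M'$ is a solid torus, and the meridian of $K$ bounds a disk in it. So $M'$ is independent of $K$ relative to its boundary. Since $W$ is simply connected, $x'$ generates $\pi_1(M')$. By (S1) its isotopy class in $M'\times S^1$ is independent of $K$ too.

Finally, the spin structure which $M$ inherits from $S^3$ extends over $W$, because the framing is even. So $x'$ has the spin framing for the induced spin structure on $M'$. This structure is determined by its restriction to $\partial M'=\partial M$, which for every $K$ is the one where the meridian and the longitude both bound.
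\end{proof}

We also need some facts about trees of groups, i.e. iterated amalgamated products \cite{Se}. The vertex groups inject, and the product is torsion free if they are. Moreover:
\begin{enumerate}
\item[$(*)$] Suppose that $g$ lies in a vertex group $A$ and is not conjugate in $A$ into any adjacent edge group. Then $hgh^{-1}\in A$ implies $h\in A$.
\end{enumerate}
Indeed such a $g$ fixes just one vertex of the Bass--Serre tree.

Put $R(g,k)=gkgk^{-1}g^{-1}k^{-1}$, so that $B_3=\langle\sigma_1,\sigma_2\mid R(\sigma_1,\sigma_2)\rangle$ is the trefoil group. It is torsion free, and its central element $(\sigma_1\sigma_2)^3$ is not a power of $\sigma_1$. To \emph{tie a trefoil} on an element $g$ of a torsion free group $H$ will mean to add a generator $k$ and the relator $R(g,k)$. If $g\neq1$ this amalgamates $H$ with $B_3$ along $g=\sigma_1$. If $g=1$ it does nothing, since $R(1,k)=k^{-1}$. In both cases the new group is torsion free and contains $H$.

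The last ingredient is a variant of the Adian--Rabin construction \cite{R} which adds just one more relator than generators (compare the balanced presentations of \cite{B}). Given elements $x,g_1,\dots,g_n$ of a group $H$, define elements of $H*\langle u\rangle$ by
\begin{equation}\label{c}
c_0=ug_1u^{-1},\qquad c_i=[\,c_{i-1},\,u^{i+1}g_iu^{-i-1}\,]\quad(1\le i\le n),\qquad c=c_n .
\end{equation}
Notice that $c$ is a commutator, and that $c=1$ if some $g_i=1$. Let $H^+$ be obtained from $H$ by adding three generators $u,q,r$ and the four relators
\begin{equation}\label{rel}
R(c,q),\qquad R(c,r),\qquad uq^{-4},\qquad xr^{-4}.
\end{equation}

\begin{lem}\label{G}
Suppose that $H$ is torsion free and $x,g_1,\dots,g_n$ are all nontrivial. Then $H^+$ is the amalgamated product of $H*\langle u\rangle$ with two copies of $B_3$, along the subgroups $\langle c,u\rangle$ and $\langle c,x\rangle$. In particular $H$ injects into $H^+$.
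\end{lem}

\begin{proof}
The subgroups $H_j=u^jHu^{-j}$ generate their free product. By induction $c_i$ is a nontrivial element of $H_1*\dots*H_{i+1}$. Since $x\in H_0$ and there is no torsion, $c$ and $x$ freely generate a free group.

By the theorems of Kurosh and Grushko, a two-generator subgroup of $H*\langle u\rangle$ is free of rank two, cyclic, or conjugate into $H$. Under the projection to $\langle u\rangle$ the element $u$ survives while $c\ne1$ dies. This excludes the last two cases for $\langle c,u\rangle$. So $c$ and $u$ also freely generate a free group.

The standard representation $B_3\to SL_2(\Z)$ sends $\sigma_1$ and $\sigma_2^4$ to
$\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and
$\left(\begin{smallmatrix}1&0\\-4&1\end{smallmatrix}\right)$.
This pair is conjugate over $\mathbf R$ to Sanov's pair
$\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$,
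$\left(\begin{smallmatrix}1&0\\-2&1\end{smallmatrix}\right)$,
so $\sigma_1$ and $\sigma_2^4$ freely generate a free group. We may therefore amalgamate one copy of $B_3$ by $(\sigma_1,\sigma_2^4)=(c,u)$, and another by $(\sigma_1,\sigma_2^4)=(c,x)$. Calling the two copies of $\sigma_2$ by $q$ and $r$ gives the relators (\ref{rel}).
\end{proof}

\section{Applications}

Fix a basis $m,x,y$ of $P=\pi_1(T^3)$, and let
$$S=\{\,mx^ay^b\mid a,b\in\Z\,\}\cong\Z^2 .$$
If $m$ is the meridian of a torus in $S^4$, and $x,y$ are null-homologous in its exterior, then $S$ lists the fillings which are homology spheres. The following answers the question of \cite{L}. It says in particular that all of these fillings can be standard while all of their cores are different.

\begin{thm}\label{main}
Let $B$ be either a nonempty finite subset of $S$, or all of $S$. There is a compact smooth $4$-manifold $E$ with $\partial E=T^3$ such that:
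\begin{enumerate}
\item[(a)] $E(v)$ is diffeomorphic to $S^4$ for every $v\in B$;
\item[(b)] $E(v)$ is not simply connected if neither $v$ nor $v^{-1}$ is in $B$;
\item[(c)] the tori $T_v\subset S^4$, $v\in B$, are pairwise topologically inequivalent.
\end{enumerate}
\end{thm}

\begin{proof}
We build $E$ in two stages, first by knot surgeries and then by surgering loops.

\smallskip
\emph{The knot surgeries.} Let $Q=S^1\times S^1\times D^2$, and call the three circle factors of its boundary $x,m,y$, in this order. It contains the disjoint tori
$$T_1=S^1\times S^1\times 0,\qquad T_2=S^1\times pt\times\{|w|=1/2\}.$$
Each is the product of the circle $x$ with a knot in $S^1\times D^2$, and we take tubular neighborhoods of the same product form. Their complement is $T^2\times\Pi$, where $T^2$ is spanned by $x,y$ and $\Pi$ is a pair of pants. Write the boundary loops of $\Pi$ as $m$, $m'$ and $mm'$.

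Let $N$ be the result of knot surgery on both $T_1$ and $T_2$, using the trefoil, with its meridian going to $x$ each time. Thus $N$ is $T^2\times\Pi$ with two copies of $M\times S^1$ attached. Since $\partial M$ is incompressible, $\pi_1(N)$ is a tree of groups with middle vertex group $\langle x,y\rangle\times\pi_1(\Pi)$. It has the following properties, for every $v\in S$.

\begin{enumerate}
\item[(i)] \emph{Surgering $x$ in $N(v)$, with the product framing, gives $S^4$.}
\item[(ii)] \emph{The group $\pi_1(N)$ is torsion free, it contains $P$, and $[m,m']\ne1$ in it. The centralizer of $v$ is $P$, and $v$ is not conjugate to any other element of $S$.}
\item[(iii)] \emph{The group $\pi_1(N(v))$ is torsion free, it contains $\langle x,y\rangle\cong\Z^2$, and $[m,m']=1$ in it.}
\end{enumerate}

To see (i), let $N_x$ and $Q_x$ be the results of surgering $x$. The framed loop $x$ can be moved through $T^2\times\Pi$ to lie next to either torus. So two applications of Theorem \ref{A} give $N_x\cong Q_x$ relative to the boundary. Since $x,y,v$ is a basis of $P$, the filling $Q(v)$ is $S^1\times S^3$, and $x$ generates its fundamental group. Now apply (S3).

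To see (ii), note that $v$ projects to $m\in\pi_1(\Pi)$, which is not conjugate to a power of $m'$ or of $mm'$. By $(*)$, the centralizer of $v$ and its conjugates in $S$ can be computed in $\langle x,y\rangle\times\pi_1(\Pi)$, where the claims are clear.

To see (iii), choose a map $\Pi\to T^2$ taking $m$ to $x^{-a}y^{-b}$, where $v=mx^ay^b$. Translating the fibers of $T^2\times\Pi$ by this map takes $v$ to $m$. So filling $T^2\times\Pi$ along $v$ gives $T^3\times I$. Hence $N(v)$ consists of two copies of $M\times S^1$ joined along an incompressible $T^3\times I$, which contains $x,y,m,m'$. This gives (iii).

The diffeomorphism $N_x\cong Q_x$ has two further consequences. As $\pi_1(Q_x)=\langle m\rangle$, there is a homomorphism $\xi:\pi_1(N)\to\Z$ with $\xi(m)=1$ and $\xi(x)=\xi(y)=0$. And as $Q_x\subset S^4$ is spin, $N$ has a spin structure for which the product framing of $x$ is the spin framing.

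\smallskip
\emph{The loops.} Let $D\subset S\cong\Z^2$ be the set
$$D=\{(0,0),\,(1,0),\,(3,0),\,(0,1),\,(0,4)\}.$$
Only the identity preserves $D$ among the affine automorphisms of $\Z^2$. Indeed, the axes are the only lines containing three points of $D$, so such a map fixes the origin. It then preserves divisibility, so it fixes $(3,0)$ and $(0,4)$.

If $B$ is finite, let $g_1,\dots,g_n$ be its elements. If $B=S$, let $n=1$ and $g_1=[m,m']$. Let
$$X=N\;\#\;8\,(S^1\times S^3),$$
and call the eight new generators $u,q,r$ and $k_d$ for $d\in D$. Define $c$ by (\ref{c}), and extend the spin structure of $N$ to a spin structure $\sigma$ on $X$. Let $E$ be the result of surgering $X$ along nine disjoint loops, with their spin framings: the five loops $R(d,k_d)$, and the four loops (\ref{rel}). Then
$$G=\pi_1(E)=\Gamma^+,$$
where $\Gamma$ is $\pi_1(N)$ with a trefoil tied on each element of $D$. By (ii) and Lemma \ref{G}, we have $P\subset\pi_1(N)\subset\Gamma\subset G$.

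Extend $\xi$ to $\pi_1(X)$ by $\xi(k_d)=1$ and $\xi(u)=\xi(q)=\xi(r)=0$. It vanishes on the nine loops, so it descends to $G$.

\smallskip
\emph{Proof of} (a). Let $v\in B$. Since $\xi(v)=1$, one of the spin structures $\sigma$ and $\sigma+\xi$ extends over $X(v)$. By (S2) both give the same framings to the nine loops and to $x$. So we may treat all nine surgeries as spin surgeries on $X(v)=N(v)\#8(S^1\times S^3)$.

Some $g_i$ is trivial in $\pi_1(N(v))$: either it equals $v$, or it is $[m,m']$ and (iii) applies. Hence $c=1$, and the loops $R(c,q)$ and $R(c,r)$ are homotopic to $q^{-1}$ and $r^{-1}$. By (S1) and (S3), surgering them removes two summands. Then $uq^{-4}$ is homotopic to $u$, and surgering it removes a third. Next $xr^{-4}$ is homotopic to $x$, whose spin framing is the product framing. By (i), surgering it leaves $S^4\#5(S^1\times S^3)$. Here every $d\in D$ is trivial, so the loops $R(d,k_d)$ are homotopic to the $k_d^{-1}$. They remove the last five summands, and $E(v)\cong S^4$.

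\smallskip
\emph{Proof of} (b). If neither $v$ nor $v^{-1}$ is in $S$, then $\xi(v)\neq\pm1$, and $\pi_1(E(v))$ maps onto the nontrivial group $\Z/\xi(v)\Z$. So assume that $B$ is finite and $v\in S-B$. Then $\pi_1(E(v))=H^+$, where $H$ is $\pi_1(N(v))$ with trefoils tied on the images of the elements of $D$. By (iii), $H$ is torsion free and contains $\langle x,y\rangle\cong\Z^2$. In $H$ we have $g_i=g_iv^{-1}$, which is a nontrivial element of $\langle x,y\rangle$. So Lemma \ref{G} applies, and $H^+$ contains $H\neq1$.

\smallskip
\emph{Proof of} (c). We first show that for $v\in S$,
\begin{equation}\label{cent}
\text{the centralizer of $v$ in $G$ equals $P$ if and only if $v\notin D$.}
\end{equation}
The edge groups $\langle c,u\rangle$ and $\langle c,x\rangle$ of Lemma \ref{G} lie in $\ker\xi$, while $\xi(v)=1$. By $(*)$ the centralizer of $v$ lies in $\Gamma*\langle u\rangle$, and hence in $\Gamma$. If $v$ is conjugate in $\pi_1(N)$ to $d^j$ with $d\in D$, then applying $\xi$ gives $j=1$, and (ii) gives $v=d$. So when $v\notin D$ the centralizer lies in $\pi_1(N)$ by $(*)$, and equals $P$ by (ii). When $v\in D$ it contains $(vk_v)^3$, which is not in $\pi_1(N)$. This proves (\ref{cent}).

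Now suppose that a homeomorphism of $S^4$ takes $T_v$ to $T_w$, with $v,w\in B$. It takes the tubular neighborhoods of $T_v$ to a neighborhood basis of $T_w$. So it identifies the fundamental groups of the punctured tubular neighborhoods, compatibly with their maps to the groups of the complements and of the tori. The kernels of the latter maps are generated by the meridians. We obtain an automorphism $\phi$ of $G$ with $\phi(P)=P$ and $\phi(v)=w^{\epsilon}$, where $\epsilon=\pm1$.

By Alexander duality $H_1(E)=\Z$, so $\xi$ is the abelianization and $\xi\circ\phi=\epsilon\,\xi$. Hence the automorphism $g\mapsto\phi(g)^\epsilon$ of $P$ restricts to an affine automorphism of $S$ taking $v$ to $w$. An element and its inverse have the same centralizer, so by (\ref{cent}) this automorphism preserves $D$. Therefore it is the identity, and $v=w$.
\end{proof}

\begin{cor}
For every $n=1,2,\dots,\infty$ there is a compact $4$-manifold which is the exterior of exactly $n$ inequivalent smooth tori in $S^4$.
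\end{cor}

\begin{proof}
Choose $B$ with $n$ elements. A torus with exterior $E$ is the core of a filling $E(v)\cong S^4$. By (b) we may take $v\in B$, and by (a) and (c) the elements of $B$ give $n$ inequivalent tori.
\end{proof}

\begin{rem}
The two knot surgeries play different roles. The one on $T_1$ makes $y$ nontrivial, so that all elements of $S$ are distinct in $\pi_1(N)$. The one on $T_2$ supplies the element $[m,m']$, which dies in all of these fillings. Theorem \ref{A} removes both, but only after a filling has turned the loop $xr^{-4}$ into $x$.
\end{rem}

\begin{rem}
For any closed connected smooth $4$-manifold $Y$, the tori $T_v\subset S^4\#Y=Y$ have the common exterior $E\#Y$. Passing from $G$ to $G*\pi_1(Y)$ changes neither (\ref{cent}) nor the kernel of the map from $P$ to first homology. So the proof of (c) still applies, and $Y$ contains infinitely many tori with the same exterior, no two of them related by a homeomorphism of $Y$.
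\end{rem}

\subsection{A twisted version of $E$}

As in \cite[Section 2.1]{A}, we can replace $T^2\times D^2$ by the disk bundle over the Klein bottle
$$C^*=S^1\times D^2\times[0,1]\,/\,(z,w,0)\sim(\bar z,\bar w,1).$$
Its core $\{w=0\}$ has the disjoint push-off $\{w=1/2\}$, so its normal Euler number is zero. Let $m$ and $y$ be the circle factors of $S^1\times\partial D^2$, and let $t$ be the loop through the fixed point $(1,1)$. Then
$$\pi_1(C^*)=\langle\, m,t\mid tmt^{-1}=m^{-1}\rangle .$$
The boundary is the torus bundle with monodromy $-I$, so every linear automorphism of the fiber gives a diffeomorphism of $\partial C^*$. For each odd $p\geq1$ we use one of these to \emph{fill} $\partial C^*$ by a second copy of $C^*$, whose meridian $\partial D^2$ goes to $m^py$.

\begin{thm}
There are infinitely many smooth Klein bottles in $S^4$, with normal Euler number zero, which have diffeomorphic exteriors and are pairwise topologically inequivalent.
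\end{thm}

\begin{proof}
Let $C^*_p$ be the $p$-th filling of $C^*$. It is the mapping torus of the covering involution on the double branched cover of the $(2,p)$ torus knot. By Zeeman's fibration theorem \cite{Z}, the exterior of $t$ in $C^*_p$ is the exterior of the $2$-twist spin of this knot. So the two surgeries on $t$ give $S^4$ and the Gluck twist of a twist-spun knot. The latter is also $S^4$, by Gordon \cite{Go} (see also \cite{Pa}).

Let $\Gamma$ be $\pi_1(C^*)$ with a trefoil tied on $m^2$, and call the new generator $k$. This group is torsion free, and
$$g_1=[\,m,\,(m^2k)^3\,]$$
is nontrivial by the normal form for amalgamated products. Form $c$ and the words (\ref{rel}) with $n=1$, and with $t$ in place of $x$. Let $E^*$ be the result of surgering $C^*\#4(S^1\times S^3)$ along $R(m^2,k)$ and these four words, with any framings. Then $\pi_1(E^*)=\Gamma^+$, which contains $\pi_1(C^*)$ by Lemma \ref{G}.

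The $p$-th filling of $E^*$ is obtained by the same five surgeries on $C_p^*\#4(S^1\times S^3)$. Surger $R(m^2,k)$ first. Now $m^p=1$ with $p$ odd, so $m$ is a power of $m^2$ and commutes with $(m^2k)^3$. Hence $g_1=1$ and $c=1$. As before, the first three loops of (\ref{rel}) remove the summands $q,r,u$, and the fourth becomes homotopic to $t$. So the filling is $C^*_p\#(S^1\times S^3)$ surgered along $R(m^2,k)$ and $t$. We now do these two surgeries in the opposite order. Surgering $t$ gives $S^4\#(S^1\times S^3)$, where $R(m^2,k)$ is homotopic to $k^{-1}$. By (S3) the filling is $S^4$.

Its core is a Klein bottle with exterior $E^*$. The peripheral subgroup, i.e. the image of $\pi_1(\partial E^*)$ in $\pi_1(E^*)$, is $\pi_1(C^*)$, and the meridian is $m^p$. The quotient of the peripheral subgroup by the meridian is an invariant of topological equivalence, as in the proof of (c). Here it is $\Z_p\rtimes\Z$, which has exactly $p$ elements of finite order. So different $p$ give topologically inequivalent Klein bottles.
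\end{proof}

\begin{rem}
No other type of surface behaves this way. Spheres and projective planes obey the bounds of \cite{Gl} and \cite{Pr}; we do not decide whether the latter is attained. If $\chi(F)<0$, or if $F$ is a Klein bottle with nonzero normal Euler number, then the boundary of the exterior is a Haken circle bundle which is not covered by $T^3$. A diffeomorphism between two such bundles is isotopic to one preserving fibers (\cite[Theorem 3.9]{Sc} and \cite{W}). Since $\mathrm{Diff}(S^1)\simeq O(2)$, it then extends over the disk bundles preserving the zero sections, so $F$ is determined by its exterior. Thus infinitely many closed connected surfaces of a given type can share an exterior in $S^4$ exactly when they are tori, or Klein bottles with normal Euler number zero.
\end{rem}

\begin{thebibliography}{GL}

\bibitem[A]{A} S. Akbulut, \emph{Variations on Fintushel--Stern knot surgery on $4$-manifolds}, Turkish J. Math. 26 (2002), 81--92.

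\bibitem[Au]{Au} D. Auckly, \emph{Families of four-dimensional manifolds that become mutually diffeomorphic after one stabilization}, Topology Appl. 127 (2003), 277--298.

\bibitem[B]{B} M. Bridson, \emph{The complexity of balanced presentations and the Andrews--Curtis conjecture}, arXiv:1504.04187.

\bibitem[CS]{CS} S. Cappell and J. Shaneson, \emph{There exist inequivalent knots with the same complement}, Ann. of Math. 103 (1976), 349--353.

\bibitem[FS]{FS} R. Fintushel and R. Stern, \emph{Knots, links, and $4$-manifolds}, Invent. Math. 134 (1998), 363--400.

\bibitem[Gl]{Gl} H. Gluck, \emph{The embedding of two-spheres in the four-sphere}, Trans. Amer. Math. Soc. 104 (1962), 308--333.

\bibitem[Go]{Go} C. McA. Gordon, \emph{Knots in the $4$-sphere}, Comment. Math. Helv. 51 (1976), 585--596.

\bibitem[GL]{GL} C. McA. Gordon and J. Luecke, \emph{Knots are determined by their complements}, J. Amer. Math. Soc. 2 (1989), 371--415.

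\bibitem[L]{L} K. Larson, \emph{Surgery on tori in the $4$-sphere}, Math. Proc. Cambridge Philos. Soc. 164 (2018), 109--124; arXiv:1502.06834.

\bibitem[M]{M} J. M. Montesinos, \emph{On twins in the four-sphere I}, Quart. J. Math. Oxford 34 (1983), 171--199.

\bibitem[Pa]{Pa} P. S. Pao, \emph{Non-linear circle actions on the $4$-sphere and twisting spun knots}, Topology 17 (1978), 291--296.

\bibitem[Pr]{Pr} T. M. Price, \emph{Homeomorphisms of quaternion space and projective planes in four space}, J. Austral. Math. Soc. Ser. A 23 (1977), 112--128.

\bibitem[R]{R} M. Rabin, \emph{Recursive unsolvability of group theoretic problems}, Ann. of Math. 67 (1958), 172--194.

\bibitem[Sc]{Sc} P. Scott, \emph{The geometries of $3$-manifolds}, Bull. London Math. Soc. 15 (1983), 401--487.

\bibitem[Se]{Se} J.-P. Serre, \emph{Trees}, Springer, 1980.

\bibitem[W]{W} F. Waldhausen, \emph{On irreducible $3$-manifolds which are sufficiently large}, Ann. of Math. 87 (1968), 56--88.

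\bibitem[Z]{Z} E. C. Zeeman, \emph{Twisting spun knots}, Trans. Amer. Math. Soc. 115 (1965), 471--495.

\end{thebibliography}

\end{document}
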